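\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{problem}{Open Problem}
\newtheorem{alg}{Algorithm}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Bounded Partial Quotients in Higher Dimensions]{Bounded Partial Quotients: The Conjectures of Zaremba and McMullen in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analog of Zaremba's conjecture in hyperbolic dimension four and above: on the quadric of an integral Lorentzian form in at least five variables, every large admissible integer is the denominator of a uniformly badly approximable point. Over the Hurwitz quaternions and the integral octonions, every positive integer is the denominator of a reduced fraction whose partial quotients have absolute value at most $5$. We also prove the corresponding analog of McMullen's arithmetic chaos conjecture, in the strong form where the trace is prescribed.
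\end{abstract}

\maketitle

\section{Introduction:}

It is easy to write down a fraction with small partial quotients, provided that nobody specifies the denominator. Zaremba \cite{Zaremba} conjectured in 1972 that every positive integer is the denominator of a reduced fraction with partial quotients at most $5$. Bourgain and Kontorovich \cite{BK14} proved this for a set of density one with the bound $50$, which Huang \cite{Huang} lowered to $5$. Recent preprints of Shkredov \cite{Shkredov} and Zhang \cite{Zhang} treat all denominators, with a very large bound. Over the Gaussian integers, the analogous conjecture was formulated by Gonz\'alez Robert, Hussain, and Shulga \cite{GHS}, who verified it for the powers of several small numbers.

These two problems belong to hyperbolic spaces of dimension $2$ and $3$. We shall settle the corresponding problem in every dimension $n\geq 4$, where we know of no earlier result covering all denominators. Our proofs do not use the papers just mentioned, and they say nothing new about dimensions $2$ and $3$. The most concrete cases can be stated in terms of continued fractions.

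\begin{definition}[See \cite{ConwaySmith}]
Let $\Lambda_3=\ZZ\oplus\ZZ i\oplus\ZZ j$, let $\Lambda_4$ be the Hurwitz order in the quaternions, and let $\Lambda_8$ be Coxeter's order in the octonions. We regard these as lattices in $\RR^3\subset\RR^4\subset\RR^8$. The \emph{height} $h(x)$ of $x\in\QQ^d$ is the least positive integer $m$ such that $mx\in\Lambda_d$ and $m|x|^2\in\ZZ$.
\end{definition}

For a rational number $a/q$ in lowest terms, the height is $q^2$. Alternately subtracting a nearest point of $\Lambda_d$ and inverting produces a finite expansion $x=[a_0;a_1,\ldots,a_N]$, and we call $a_1,\ldots,a_N$ the \emph{partial quotients} of $x$. Ties may be broken in any manner. For $d=3$, this is an instance of Sheydvasser's twisted Euclidean algorithm \cite{Sheydvasser}, with $\Lambda_3$ the set of elements of $\Lambda_4$ fixed by an orthogonal involution. All three expansions are Iwasawa continued fractions in the sense of Lukyanenko and Vandehey \cite{LV}.

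A \emph{denominator} of a rational quaternion $x$ is a generator of the right ideal $\{b\in\Lambda_4\mid xb\in\Lambda_4\}$. In a non-commutative principal ideal domain, the role of associates is played by \emph{similar} elements: $b$ and $b'$ are similar if $\Lambda_4/b\Lambda_4\cong\Lambda_4/b'\Lambda_4$ as right modules.

\begin{theorem}\label{Explicit}
Let $d\in\{3,4,8\}$, and put $C_3=6$ and $C_4=C_8=5$.
\begin{enumerate}
\item Every positive integer is the height of some $x\in\QQ^d$ whose partial quotients have absolute value at most $C_d$.
\item For every positive integer $q$, there exists $a\in\Lambda_d$ with $\gcd(|a|^2,q)=1$ such that the partial quotients of $a/q$ have absolute value at most $C_d$.
\item Every non-zero Hurwitz integer is similar to a denominator of a rational quaternion whose partial quotients have absolute value at most $5$.
\end{enumerate}
\end{theorem}

The phenomenon does not depend on the existence of a Euclidean algorithm, and we give two more general results.

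\subsection{Badly Approximable Points on Quadrics:}

Let $Q$ be an integral quadratic form of signature $(n,1)$ on $L=\ZZ^{n+1}$, and let $\|\cdot\|$ be the Euclidean norm. Fix an integer $r$ and a non-zero linear form $\ell:L\to\ZZ$, which plays the part of the denominator.

\begin{definition}
A non-zero vector $v\in L$ is \emph{$c$-badly approximable} if $\dist(x,\RR v)\geq c$ for every $x\in L\setminus\RR v$ with $Q(x)=0$. An integer $m$ is \emph{admissible} if for every prime $p$ there is a primitive $v\in L\otimes\ZZ_p$ with $Q(v)=r$ and $\ell(v)=m$.
\end{definition}

\begin{theorem}\label{Quadrics}
Let $n\geq4$. Suppose that either $r=0$, or the restriction of $Q$ to $\ker\ell$ is non-degenerate and isotropic. Then there exists $c>0$ such that for every admissible $m$ with $|m|$ sufficiently large, there is a primitive, $c$-badly approximable $v\in L$ with
\[
Q(v)=r,\qquad \ell(v)=m,\qquad \|v\|\leq |m|/c.
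\]
If $\ker\ell$ is non-degenerate, the number of such $v$ is $\gg_\epsilon|m|^{1-\epsilon}$.
\end{theorem}

For comparison, the primitive zeros of $z^2-mm'$ are the triples $(m,z,m')=\pm(q^2,aq,a^2)$ with $\gcd(a,q)=1$. For this form, with $r=0$ and $\ell=m$, the conclusion of Theorem \ref{Quadrics} is Zaremba's conjecture with an unspecified bound. The form $|z|^2-mm'$ with $z\in\ZZ[i]$ gives the Gaussian problem with the norm of the denominator prescribed. Another special case concerns intrinsic approximation on spheres, as studied in \cite{KM}.

\begin{corollary}\label{Spheres}
For each $d\geq3$ there exists $c>0$ with the following property. If $q$ is the least common denominator of a rational point of $S^d$, then it is the least common denominator of a rational point $x\in S^d$ such that $\|x-x'\|\geq c/q'$ for every other rational point $x'\in S^d$, where $q'$ is the least common denominator of $x'$.
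\end{corollary}

\subsection{Low-Lying Closed Geodesics:}

McMullen's arithmetic chaos conjecture (see \cite{McMullen} and \cite[\S1.2]{BK18}) predicts that a single compact subset of the modular surface contains exponentially many closed geodesics defined over each real quadratic field. Bourgain and Kontorovich \cite{BK18} strengthened this to a conjecture which asks for many such geodesics of every large trace $t$, that is, of length $2\cosh^{-1}(t/2)$. Mercat \cite{Mercat} showed that Zaremba's conjecture yields low-lying geodesics over every field, but his construction does not prescribe the trace. As far as we know, the problem for every trace is still open on the modular surface.

Recall that the non-cocompact arithmetic lattices in $\text{Isom}(\HH^n)$ are those commensurable with a group $O(L,Q)$ with $Q$ isotropic, up to conjugacy. A geodesic is \emph{defined over} $K$ if its endpoints are $K$-rational points of the quadric $Q=0$. We allow closed geodesics to be traversed more than once, but we count them by their images.

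\begin{theorem}\label{Chaos}
Let $M$ be a non-compact arithmetic hyperbolic orbifold of dimension $n\geq4$. There exist a compact set $Y\subset M$ and an integer $j\geq1$ such that for every integer $t\geq3$, the set $Y$ contains $\gg_\epsilon t^{1-\epsilon}$ closed geodesics of length $2j\cosh^{-1}(t/2)$, all defined over $\QQ(\sqrt{t^2-4})$. Every commensurability class contains an orbifold for which $j=1$.
\end{theorem}

Letting $t$ run through the traces of the powers of a unit gives arithmetic chaos in $M$. The exponent is the one for \emph{all} closed geodesics of trace $t$ on the modular surface, low-lying or not.

All three theorems rest on the same observation. A rational sphere without rational points consists of badly approximable points. For circles in the complex plane this is due to Bosma and Gruenewald \cite{BG} and Hines \cite{Hines}, following examples of Hensley. We show that rational points extremely close to such a sphere inherit the property, and that when the sphere is two-dimensional, finding one with a given denominator amounts to representing a number by a definite ternary form. There are precedents for this strategy. Mesirov and Sweet \cite{MS} treat irreducible denominators in $\mathbb{F}_2[X]$ through an algebraically defined set of badly approximable series, and Kontorovich \cite{Soddy} obtains all large admissible bends of a Soddy packing from representations by quadratic forms.

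\section{The Nearest Point Algorithm:}

We shall use the following standard properties of $\Lambda_d$; see \cite{ConwaySmith,Sheydvasser}. It is closed under conjugation, $|a|^2\in\ZZ$ for all $a\in\Lambda_d$, all of its coordinates lie in $\frac12\ZZ$, and $\Lambda_d\cap\RR^3=\Lambda_3$. Its covering radius $\kappa$ is $\sqrt3/2$ if $d=3$ and $1/\sqrt2$ if $d=4,8$. Inversion is given by $x^{-1}=\overline{x}/|x|^2$.

\begin{alg}\label{Algorithm}
Given $x\in\QQ^d$, choose $a_0\in\Lambda_d$ nearest to $x$ and set $x_0=x-a_0$. While $x_k\neq0$, choose $a_{k+1}\in\Lambda_d$ nearest to $x_k^{-1}$ and set $x_{k+1}=x_k^{-1}-a_{k+1}$. Put $\delta_{-1}=1$ and $\delta_k=|x_0|\cdots|x_k|$. The following hold.
\begin{enumerate}
\item If $x_k\neq0$, then $h(x_k^{-1})=h(x)\delta_k^2$. In particular, the algorithm halts.
\item There are points $\xi_k\in\QQ^d$, with $\xi_0=a_0$, such that the numbers $q_k=\sqrt{h(\xi_k)}$ satisfy
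\[
|x-\xi_k|=\frac{\delta_k}{q_k}\quad(k\geq0),\qquad |\xi_k-\xi_{k-1}|=\frac1{q_kq_{k-1}}\quad(k\geq1).
\]
\end{enumerate}
\end{alg}

\begin{proof}[Proof of Correctness]
On $\RR\oplus\RR^d\oplus\RR$, consider the pairing
\[
P\big((m_1,z_1,m_1'),(m_2,z_2,m_2')\big)=m_1m_2'+m_1'm_2-2\langle z_1,z_2\rangle.
\]
Put $X(y)=(1,y,|y|^2)$ and $X_\infty=(0,0,1)$. Then $P(X(y),X(y'))=|y-y'|^2$ and $P(X(y),X_\infty)=1$. For rational $y$, the vector $h(y)X(y)$ is primitive in the lattice $\ZZ\oplus\Lambda_d\oplus\ZZ$. This lattice and the pairing are preserved by the maps
\[
T_a(m,z,m')=(m,\,z+ma,\,m'+2\langle z,a\rangle+m|a|^2),\qquad J(m,z,m')=(m',\overline z,m),
\]
where $a\in\Lambda_d$. They satisfy $T_aX(y)=X(y+a)$ and $JX(y)=|y|^2X(y^{-1})$ for $y \neq 0$, while $T_a$ fixes $X_\infty$ and $J$ exchanges $X_\infty$ with $X(0)$.

Let $G_k=T_{a_0}JT_{a_1}\cdots JT_{a_k}$. By induction, $G_kX(x_k)=\delta_{k-1}^{-2}X(x)$. Comparing primitive vectors gives $h(x_k)=h(x)\delta_{k-1}^2$, and applying $J$ gives the formula in (1). Since $\delta_k\leq\kappa^{k+1}$ and heights are at least $1$, the algorithm halts.

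Next, let $u_k=G_kX(0)$. Then $P(X(x),u_k)=\delta_{k-1}^2|x_k|^2=\delta_k^2<1$, so $u_k\neq X_\infty$. Being primitive, $u_k$ is therefore of the form $h(\xi_k)X(\xi_k)$, and the first formula in (2) follows. The second holds because $u_{k-1}=G_kX_\infty$, so that $P(u_k,u_{k-1})=1$.
\end{proof}

\begin{corollary}\label{Upper}
For every $k$, we have $q_k\delta_k\leq|x_k|+\gamma|x_k|^2$, where $\gamma=\kappa/(1-\kappa^2)$.
\end{corollary}

\begin{proof}
Let $\theta_k=q_k\delta_{k-1}$, so that $\theta_0=1$. Multiplying $|x-\xi_{k-1}|\leq|\xi_k-\xi_{k-1}|+|x-\xi_k|$ by $q_kq_{k-1}$ gives
\[
\theta_k\leq1+\theta_{k-1}|x_{k-1}||x_k|.
\]
By induction $\theta_k\leq1/(1-\kappa^2)$, and substituting this back yields $\theta_k\leq1+\gamma|x_k|$. Finally, $q_k\delta_k=\theta_k|x_k|$.
\end{proof}

\section{A Sphere Without Rational Points:}

Let $\omega=1+i+j$, and for $y=y_1+y_2i+y_3j\in\RR^3$ define
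\[
f(y)=|y|^2-(y_1+y_2+y_3)-1=\left|y-\frac\omega2\right|^2-\frac74.
\]
Since $7$ is not a sum of three rational squares, $h(y)f(y)$ is a non-zero integer for every $y\in\QQ^3$. We are interested in the points where this integer is as small as possible.

\begin{lemma}\label{Digits}
If $x\in\QQ^3$ and $h(x)f(x)=\pm1$, then the partial quotients of $x$ with respect to $\Lambda_d$ have absolute value at most $C_d$.
\end{lemma}

\begin{proof}
Fix $k$ with $x_k\neq0$, and write $s=|x_k|$ and $\tau=q_k\delta_k$. We claim that
\begin{equation}\label{Key}
1\leq\tau^2+s^2+\tau\sqrt{7+4s^2}.
\end{equation}
If $\xi_k\notin\RR^3$, then $q_k^2\xi_k\in\Lambda_d$ has a coordinate beyond the third of absolute value at least $1/2$. Hence $\tau=q_k^2|x-\xi_k|\geq1/2$, and \eqref{Key} holds. Suppose instead that $\xi_k\in\RR^3$. By part (1) of Algorithm \ref{Algorithm}, we have $|f(x)|=1/h(x)\leq\delta_k^2\leq s^2$. It follows that
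\begin{align*}
1\leq q_k^2|f(\xi_k)|&\leq q_k^2|f(x)|+q_k^2|x-\xi_k|\left(|x-\xi_k|+2\left|x-\frac\omega2\right|\right)\\
&\leq\tau^2+\delta_k^2+\tau\sqrt{7+4f(x)},
\end{align*}
which again gives \eqref{Key}. We now combine this with the bound $\tau\leq s+\gamma s^2$ of Corollary \ref{Upper}.

If $d=3$, then $\gamma=2\sqrt3$. If $s\leq0.192$, then $\tau<0.32$ and the right side of \eqref{Key} is less than $0.1024+0.0369+0.8557<1$. So $s>0.192$, and $|a_{k+1}|\leq1/s+\kappa<6.08<\sqrt{37}$.

If $d=4$ or $8$, then $\gamma=\sqrt2$. If $s\leq0.23$, then $\tau<0.305$ and the right side of \eqref{Key} is less than $0.0931+0.0529+0.8193<1$. So $s>0.23$, and $|a_{k+1}|<5.06<\sqrt{26}$.

As $|a_{k+1}|^2$ is an integer, the lemma follows.
\end{proof}

To produce such points, we use the theorem of Legendre and Gauss: a positive integer that is not of the form $4^e(8k+7)$ equals $|y|^2$ for some $y\in\Lambda_3$ whose coordinates have no common odd prime factor.

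\begin{proof}[Proof of Theorem \ref{Explicit}]
(1) Given $m\geq1$, we claim that for some $\alpha\in\{\pm1\}$ the number $N=m(7m+4\alpha)$ is not of the form $4^e(8k+7)$. There are four cases.
\begin{itemize}
\item If $m$ is odd, then $N\equiv3\pmod8$.
\item If $m=2u$ with $u$ odd, then $N/4=7u^2+2\alpha u\equiv1\pmod4$.
\item If $m=4u$ with $u$ odd, then $N=16u(7u+\alpha)$, and we can choose $\alpha$ so that $7u+\alpha\equiv2\pmod4$.
\item If $m=4u$ with $u$ even, then $7u\pm1$ are odd and distinct modulo $4$, so we can make the odd part of $N$ congruent to $1$ modulo $4$.
\end{itemize}
Choose $y\in\Lambda_3$ with $|y|^2=N$. If $m$ is odd, then $N\equiv3\pmod 8$ forces all coordinates of $y$ to be odd. If $m$ is even, then $4\mid N$ forces them all to be even. Thus $z=(y+m\omega)/2$ lies in $\Lambda_3$, and $x=z/m$ satisfies
\[
f(x)=\frac{|y|^2}{4m^2}-\frac74=\frac\alpha m.
\]
Then $m|x|^2=\alpha+m+z_1+z_2+z_3$ is an integer, so $h(x)\mid m$. Since $h(x)f(x)$ is an integer, $m\mid h(x)$. Therefore $h(x)=m$, and Lemma \ref{Digits} applies.

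(2) Take $N=7q^2+4\alpha$. If $q$ is odd, then $N\equiv3\pmod8$. If $q$ is even, we can choose $\alpha=\pm1$ so that $N/4\equiv1$ or $2\pmod4$. As before, we get $y\in\Lambda_3$ with $|y|^2=N$ and $a=(y+q\omega)/2\in\Lambda_3$, and $f(a/q)=\alpha/q^2$. This equation shows that $|a|^2\equiv\alpha\pmod q$. Hence $\gcd(|a|^2,q)=1$ and $h(a/q)=q^2$, so Lemma \ref{Digits} applies.

(3) Let $b\in\Lambda_4$ be non-zero. We may assume that $m=|b|^2>1$. Let $g$ be the largest odd integer with $b\in g\Lambda_4$, so that $g^2\mid m$. With $N$ as in (1), the integer $N/g^2$ is again not of the form $4^e(8k+7)$. We can therefore choose $y$ in (1) so that the odd part of the greatest common divisor of its coordinates is exactly $g$. Let $b'$ be a denominator of the resulting point $x$. We compare the finite modules $\Lambda_4/b\Lambda_4$ and $\Lambda_4/b'\Lambda_4$ one prime at a time.

For odd $p$, the ring $\Lambda_4\otimes\ZZ_p$ is isomorphic to $\text{Mat}(2,\ZZ_p)$. Let the elementary divisors of $x$ be $p^{-e},p^{-e'}$ with $e\geq e'$, and write $e_+=\max(e,0)$. The elementary divisors of $b'$ are then $p^{e_+},p^{e'_+}$, and
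\[
\ord_p(m)=\ord_p h(x)=\max(0,e,e+e')=e_++e'_+.
\]
The largest power of $p$ dividing both $m$ and $z=mx$ is $p^{e'_+}$. As $y=2z-m\omega$, this says that $e'_+=\ord_p(g)$. So $b$ and $b'$ have the same elementary divisors at $p$.

For $p=2$, the ring $\Lambda_4\otimes\ZZ_2$ is the valuation ring of a division algebra, so a right ideal is determined by the valuation of the norm of a generator. Both $\ord_2|b'|^2$ and $\ord_2h(x)$ equal $\max(0,-\ord_2|x|^2)$, and so $b$ and $b'$ generate the same ideal there.
\end{proof}

\begin{remark}
For $q=10$ we may take $\alpha=-1$ and $y=26+4i+2j$. With $d=3$, this gives
\[
\frac{18+7i+6j}{10}=[2+i+j;\ -1+i+j,\ 1-2j,\ 1-2j,\ -i-j].
\]
\end{remark}

\section{Anisotropic Subspaces:}

From now on, $Q$ has signature $(n,1)$ with $n\geq4$. We write $V=L\otimes\QQ$ and $B(x,y)=Q(x+y)-Q(x)-Q(y)$, and a subscript $p$ denotes completion at $p$. The sphere of the previous section is replaced by a subspace $W\subset V$ that is \emph{anisotropic}, meaning that $Q$ has no non-trivial rational zero on it. Here is the substitute for Lemma \ref{Digits}.

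\begin{lemma}\label{Liouville}
Let $W\subset V$ be anisotropic and let $R>0$. There exists $c>0$ such that every non-zero $v\in L$ with $Q(v)=r$ and $\dist(v,W)\leq R$ is $c$-badly approximable.
\end{lemma}

\begin{proof}
Since $W$ is rational, there exists $0<\eta<1$ such that every point of $L\setminus W$ is at distance more than $\eta(R+1)$ from $W$. Consequently,
\begin{equation}\label{Gap}
\text{if }x=\lambda v+y\in L,\quad Q(x)=0,\quad|\lambda|\leq\eta,\quad\|y\|\leq\eta,\quad\text{then }x=0.
\end{equation}
Suppose that $x=\lambda v+y\in L\setminus\RR v$ is a zero of $Q$ with $\|y\|<c\leq\eta^2$. By \eqref{Gap}, $|\lambda|>\eta$. Since $Q(y)=-\lambda\big(B(x,v)-\lambda r\big)$, we have
\[
B(x,v)-\lambda r=O(c^2/\eta),
\]
with an implied constant depending only on $Q$.

If $r\neq0$, consider
\[
x'=rx-B(x,v)v=\big(\lambda r-B(x,v)\big)v+ry.
\]
This is a non-zero vector of $L$ with $Q(x')=0$, which contradicts \eqref{Gap} when $c$ is small. If $r=0$ and $c$ is small, then the integer $B(x,v)$ is zero. By Dirichlet's theorem, there are integers $k,k'$ with $1\leq k\leq1/\eta$ and $|k\lambda-k'|\leq\eta$. Then $kx-k'v=(k\lambda-k')v+ky$ is a non-trivial zero of $Q$, which again contradicts \eqref{Gap}.
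\end{proof}

By Meyer's theorem, $V$ is isotropic. It therefore admits coordinates
\begin{equation}\label{Coordinates}
V=\QQ\oplus V_0\oplus\QQ,\qquad Q(m,z,m')=Q(z)-mm',
\end{equation}
where $V_0$ is positive definite of dimension $n-1\geq3$. Recall that a non-degenerate ternary form over $\QQ_p$ represents every square class if it is isotropic, and all but one if it is not.

\begin{lemma}\label{Existence}
If $A\subset V_0$ has dimension $3$, then there is a rational $\rho>0$ such that $A\perp\langle-\rho\rangle$ is anisotropic. Furthermore, $V$ contains an anisotropic subspace $W$ of signature $(3,1)$ such that $W\cap\ker\ell$ is positive definite of dimension $3$.
\end{lemma}

\begin{proof}
Since $A$ is anisotropic over $\RR$, Hilbert reciprocity shows that it is anisotropic over some $\QQ_p$. Take $\rho>0$ in the square class that $A_p$ omits. Then $W_0=A\perp\QQ(1,0,\rho)$ is anisotropic of signature $(3,1)$.

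The hyperplane $\ker\ell$ contains a positive definite subspace of dimension $3$. The orthogonal complement of this subspace is spanned by vectors on which $Q$ is negative, so one of them lies outside $\ker\ell$. By Witt's theorem, there is thus some $g\in O(V\otimes\RR)$ such that $g(W_0\otimes\RR)$ meets $\ker\ell\otimes\RR$ in a positive definite space of dimension $3$. This is an open condition on $g$. As $g$ is a product of reflections, it is a limit of elements of $O(V)$, and we may take $W=gW_0$ with $g$ rational.
\end{proof}

\section{Representations by Ternary Forms:}

In place of the three squares theorem, we shall use the theorem of Duke and Schulze-Pillot. Given a finite set of primes $S$, call a non-zero rational number \emph{$S$-exceptional} if its valuation is even at every prime outside $S$.

\begin{theorem}[See \cite{Duke,DSP}]\label{Ternary}
Let $A$ be a positive definite ternary quadratic space over $\QQ$, let $\Lambda\subset A$ be a lattice, and let $S\ni2$ be a finite set of primes such that $\Lambda_p$ is unimodular for $p\notin S$. For each $p\in S$, let $\Omega_p\subset A_p$ be a compact open set on which $Q$ does not vanish. Suppose that $D\in\ZZ[1/S]$ is sufficiently large, is not $S$-exceptional, and lies in $Q(\Omega_p)$ for all $p\in S$. Then there are $\gg_\epsilon D^{1/2-\epsilon}$ vectors $a\in A$ such that
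\[
Q(a)=D,\qquad a\in\Omega_p\ \ (p\in S),\qquad a\in\Lambda_p\setminus p\Lambda_p\ \ (p\notin S).
\]
\end{theorem}

\begin{proof}
We explain how this formulation is obtained from the usual one. The vectors lying in $\Omega_p$ for $p\in S$ and in $\Lambda_p$ for $p\notin S$ form a finite union of lattice cosets. After scaling $Q$ by an integer supported on $S$, their theta series is a modular form of weight $3/2$ with level supported on $S$. It is the sum of three parts \cite{DSP}; see also \cite{KK}. The first is an Eisenstein series, whose coefficient at $D$ is a positive constant times $D^{1/2}$ times the product of the local densities. The second is a combination of unary theta series, which is supported on $S$-exceptional numbers. The third is a cusp form orthogonal to the unary theta series. Its coefficient at $D$ is $O(D^{13/28+\epsilon})$ \cite{Duke,DSP}; note that the valuations of $D$ at the primes of $S$ are bounded.

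We impose primitivity by M\"obius inversion over the integers $k$ prime to $S$ with $k^2\mid D$. Only finitely many sets $k^{-1}\Omega_p$ occur, and no $D/k^2$ is $S$-exceptional. So the total error is $O(D^{13/28+\epsilon})$, and the local densities outside $S$ are replaced by the primitive ones. These equal $1-p^{-2}$ if $p\mid D$ and $1+\chi(p)/p$ otherwise, where $\chi$ is a quadratic character of conductor $O(D)$. Their product is $\gg_\epsilon D^{-\epsilon}$ by Siegel's bound for $L(1,\chi)$. Finally, for $p\in S$ the map $Q$ is a submersion on $\Omega_p$. The local density is therefore a positive, locally constant function on the compact set $Q(\Omega_p)$, and so is bounded below.
\end{proof}

The numbers that we need to represent are values of quadratic polynomials, and these can be exceptional infinitely often. We get around this by using three polynomials at once.

\begin{lemma}\label{Three}
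Let $b,e\in V$ be linearly independent with $Q(e)<0$, and define
\[
D_\lambda(X)=r-Q(\lambda b+Xe).
\]
Let $S$ be a finite set of primes. Any infinite set of positive integers contains $\lambda_1,\lambda_2,\lambda_3$ such that for every integer $m$ with $|m|$ sufficiently large, at least one of the numbers $D_{\lambda_i}(m)$ is not $S$-exceptional.
\end{lemma}

\begin{proof}
The plane spanned by $b$ and $e$ has signature $(1,1)$, so $Q(b+Xe)$ has two distinct real roots. The roots of $D_\lambda$, divided by $\lambda$, converge to these as $\lambda\to\infty$. Thus $D_\lambda$ has simple roots for large $\lambda$, and the larger of their absolute values tends to infinity. On the other hand, for fixed $X\neq0$ the polynomial $\lambda\mapsto D_\lambda(X)$ is non-constant, since $Q(b)$ and $B(b,e)$ do not both vanish.

We can therefore choose $\lambda_1<\lambda_2<\lambda_3$ in succession so that each $D_{\lambda_i}$ has a simple root which is not a root of the other two. Their product $F$ has at least three simple roots. If all three values $D_{\lambda_i}(m)$ are $S$-exceptional, then $F(m)=uy^2$ with $y\in\QQ$ and $u$ one of the finitely many square-free integers supported on $S$. By Siegel's theorem on the hyperelliptic equation (see \cite{Baker}), this happens for only finitely many integers $m$.
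\end{proof}

\section{Integer Points Near Anisotropic Subspaces:}

We can now prove the result from which the remaining theorems follow.

\begin{theorem}\label{Near}
Under the hypotheses of Theorem \ref{Quadrics}, there exist $R>0$ and finitely many anisotropic subspaces $W_i\subset V$ of signature $(3,1)$ with the following property. For every admissible $m$ with $|m|$ sufficiently large, there is a primitive $v\in L$ such that
\[
Q(v)=r,\qquad\ell(v)=m,\qquad\|v\|\leq R|m|,\qquad\min_i\dist(v,W_i)\leq R.
\]
If $\ker\ell$ is non-degenerate, the number of such $v$ is $\gg_\epsilon|m|^{1-\epsilon}$.
\end{theorem}

Write $\ell=B(\cdot,w)$ with $w\in V$, so that $\ker\ell$ is non-degenerate exactly when $Q(w)\neq0$. We treat the two cases separately. In both, we use the fact that the primitive vectors of $L_p$ form a compact open subset of $V_p$.

\begin{proof}[Proof when $Q(w)\neq0$]
Take $W$ as in Lemma \ref{Existence} and put $A=W\cap\ker\ell$. Let $e\in W$ be the vector orthogonal to $A$ with $\ell(e)=1$, so that $Q(e)<0$. Write $\ker\ell=A\perp C$, where $C$ is non-degenerate of dimension $n-3\geq1$. Choose lattices $\Lambda\subset A$ and $\Lambda'\subset C$, and a finite set $S\ni2$ such that for all $p\notin S$, the lattice $\Lambda_p$ is unimodular and $L_p=\Lambda_p\oplus\Lambda'_p\oplus\ZZ_pe$. For $v=a+b+me$ with $a\in A$ and $b\in C$, we have $\ell(v)=m$, and the equation $Q(v)=r$ becomes
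\[
Q(a)=r-Q(b+me).
\]

Let $\mathcal M\subset\prod_{p\in S}\ZZ_p$ be the set of tuples $(\ell(v_p))_p$, where each $v_p\in L_p$ is primitive and $Q(v_p)=r$. This set is compact and contains the admissible integers. It is therefore enough to fix $\mu\in\mathcal M$ and prove the theorem for the integers $m$ in some neighborhood of $\mu$.

We claim that the vectors $v_p=a_p+b_p+\mu_pe$ giving rise to $\mu$ can be chosen with $Q(a_p)\neq0$. Write $v_p=\beta w+u$ with $u\in(\ker\ell)_p$. If $u=0$, then $r=\beta^2Q(w)\neq0$, so $\ker\ell$ is isotropic by hypothesis, and we may replace $u$ by a small non-zero isotropic vector. Hence we may assume that $u\neq0$. It is then a smooth point of the affine quadric $\{Q=Q(u)\}$ in $(\ker\ell)_p$. This quadric is absolutely irreducible, so every $p$-adic neighborhood of $u$ is Zariski dense in it. Over an algebraic closure, it projects onto $A$, because $C$ is non-degenerate and non-zero. Thus a small perturbation of $u$ along the quadric has an $A$-component on which $Q$ does not vanish. As $w$ is orthogonal to $A$, that component is $a_p$, and the claim is proved.

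For each $p\in S$, choose compact open neighborhoods $\Omega_p\subset A_p$ of $a_p$, $\Omega'_p\subset C_p$ of $b_p$, and $U_p\subset\ZZ_p$ of $\mu_p$, such that $Q$ does not vanish on $\Omega_p$ and $a+b+me$ is primitive in $L_p$ for all $(a,b,m)\in\Omega_p\times\Omega_p'\times U_p$. The set $Q(\Omega_p)$ is open, so after shrinking $\Omega'_p$ and $U_p$ we also have
\[
r-Q(b+me)\in Q(\Omega_p)\qquad\text{for all }(b,m)\in\Omega'_p\times U_p.
\]
By the Chinese remainder theorem, there is a non-zero $b\in\Lambda'[1/S]$ lying in every $\Omega'_p$. Infinitely many positive integers $\lambda$ satisfy $\lambda b\in\Omega'_p$ for all $p\in S$, and we select $\lambda_1,\lambda_2,\lambda_3$ among them by Lemma \ref{Three}.

Now let $m$ be an integer lying in every $U_p$, with $|m|$ large. For some $i$, the number $D=D_{\lambda_i}(m)$ satisfies the hypotheses of Theorem \ref{Ternary}, and $D\sim|Q(e)|m^2$. We obtain $\gg_\epsilon|m|^{1-\epsilon}$ vectors $a$, and for each of them $v=a+\lambda_ib+me$ is primitive in $L_p$ for every prime $p$. It satisfies $Q(v)=r$ and $\ell(v)=m$. Since $A$ is definite, $\|v\|\ll|m|$, and finally $\dist(v,W)\leq\|\lambda_ib\|$.
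\end{proof}

When $Q(w)=0$, the number to be represented may be divisible by a high power of a prime at which the ternary form is anisotropic. To deal with this, we remove square factors and allow $W$ to vary.

\begin{proof}[Proof when $Q(w)=0$]
In this case $r=0$, and we may choose the coordinates \eqref{Coordinates} so that $\ell(m,z,m')=m$. Fix $A\subset V_0$ and $\rho$ as in Lemma \ref{Existence}. For $\zeta\in V_0$ and $a\in A$, define
\[
\Phi(m,\zeta,a,\alpha)=\big(m,\ m\zeta+a,\ mQ(\zeta)+B(\zeta,a)+\rho m+\alpha\big).
\]
A direct computation gives
\begin{equation}\label{Phi}
Q\big(\Phi(m,\zeta,a,\alpha)\big)=Q(a)-m(\rho m+\alpha).
\end{equation}
In particular, for fixed $\zeta$ the vectors $\Phi(m,\zeta,a,0)$ form an anisotropic subspace $W_\zeta\cong A\perp\langle-\rho\rangle$. Choose a lattice $\Lambda'\subset V_0$, put $\Lambda=A\cap\Lambda'$, and choose a finite set $S\ni2$ such that for all $p\notin S$, the lattice $\Lambda_p$ is unimodular and $L_p=\ZZ_p\oplus\Lambda'_p\oplus\ZZ_p$.

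Map each non-zero admissible integer, together with its square classes, to the compact space
\[
\prod_{p\in S}\left(\ZZ_p\times\QQ_p^\times/\QQ_p^{\times2}\right).
\]
It is enough to fix a point $(\mu_p,\sigma_p)_p$ in the closure of the image, and to treat the non-zero integers $m$ in some neighborhood of it. Put
\[
S_0=\{p\in S\mid\mu_p=0\},\qquad t=t(m)=\prod_{p\in S_0}p^{\lfloor\ord_p(m)/2\rfloor}.
\]
For each $p\in S$, we shall find $\zeta_p\in (V_0)_p$, $\alpha_p\in\QQ_p$, a lattice $N_p\subset A_p$, and $a_p\in N_p$ with $Q(a_p)\neq0$, such that the compact open set
\[
\Omega_p=\{a\in N_p\mid\ord_pQ(a)=\ord_pQ(a_p)\}
\]
has the following properties. Whenever $m$ lies in the class $\sigma_p$ and $(m,\zeta,\alpha)$ is $p$-adically close enough to $(\mu_p,\zeta_p,\alpha_p)$,
\begin{enumerate}
\item $\Phi(m,\zeta,ta,\alpha)$ is primitive in $L_p$ for all $a\in\Omega_p$, and
\item $m(\rho m+\alpha)/t^2$ lies in $Q(a_p)\ZZ_p^{\times2}$, and hence in $Q(\Omega_p)$.
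\end{enumerate}

First, suppose that $p\notin S_0$. By compactness, $Q$ has a primitive zero $v_p=(\mu_p,z_p,m'_p)\in L_p$. With $\zeta_p=z_p/\mu_p$, we have $v_p=\Phi(\mu_p,\zeta_p,0,-\rho\mu_p)$. So $\Phi$ takes primitive values on a product of open neighborhoods of these four arguments, and we may take the third to be a lattice $N_p$. Choose $a_p\in N_p$ with $Q(a_p)\neq0$, so small that $\alpha_p=Q(a_p)/\mu_p-\rho\mu_p$ lies in the fourth neighborhood. Since $t$ is a unit at $p$, both properties hold.

Next, suppose that $p\in S_0$. Let $s$ be a representative of $\sigma_p$ of valuation $0$ or $1$, and choose $\alpha_p$ so that $(0,0,\alpha_p)$ is primitive in $L_p$. The space $A_p$ omits at most one square class. After multiplying $\alpha_p$ by a non-square unit if necessary, we can therefore write $s\alpha_p=Q(a_p)$. Let $N_p$ be any lattice containing $a_p$, and let $\zeta_p=0$. Property (2) holds because $m/t^2\in s\ZZ_p^{\times2}$ and $\rho m+\alpha\in\alpha_p\ZZ_p^{\times2}$. Property (1) holds because $t\to0$ in $\ZZ_p$ as $m\to0$, so that $\Phi(m,\zeta,ta,\alpha)$ tends to $(0,0,\alpha_p)$ uniformly on $\Omega_p$.

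Now choose $\zeta\in\Lambda'[1/S]$ and a non-zero $\alpha\in\ZZ[1/S]$ close enough to $\zeta_p$ and $\alpha_p$ for all $p\in S$. For infinitely many positive integers $\lambda$, the number $\lambda\alpha$ is equally close to every $\alpha_p$. Select $\lambda_1,\lambda_2,\lambda_3$ among these by Lemma \ref{Three}, applied with $b=(0,0,\alpha)$ and $e=(1,0,\rho)$, so that $D_\lambda(m)=m(\rho m+\lambda\alpha)$.

Let $m$ lie in the chosen neighborhood, with $|m|$ large. For some $i$, the number $D=D_{\lambda_i}(m)/t^2$ is not $S$-exceptional, and $D\gg|m|$ since $t^2\leq|m|$. By (2), Theorem \ref{Ternary} provides a vector $a$ with $Q(a)=D$. Put $v=\Phi(m,\zeta,ta,\lambda_i\alpha)$. Then $Q(v)=0$ by \eqref{Phi}, and $v$ is primitive at the primes of $S$ by (1). If $p\notin S$, then $v\in L_p$, and it is primitive there too: either $m$ is a unit, or $m\zeta+ta\equiv ta\not\equiv0\pmod{p\Lambda'_p}$. Finally, $\|v\|\ll|m|$ and $v-(0,0,\lambda_i\alpha)\in W_\zeta$.
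\end{proof}

\begin{proof}[Proof of Theorem \ref{Quadrics} and Corollary \ref{Spheres}]
The theorem follows by applying Lemma \ref{Liouville} to each of the subspaces in Theorem \ref{Near}. For the corollary, take $Q=y_0^2+\cdots+y_d^2-q^2$, $\ell=q$, and $r=0$. For large $q$ we obtain a primitive, $c$-badly approximable vector $v=q(x,1)$, and then
\[
c\leq\dist\big(q'(x',1),\RR v\big)\leq q'\|x-x'\|.
\]
The finitely many remaining $q$ are covered by decreasing $c$, since $\|x-x'\|\geq1/(qq')$ in any case.
\end{proof}

\section{Closed Geodesics of Every Trace:}

As in the palindromic constructions of \cite{Mercat}, our geodesics will be the axes of products of two involutions. We realize $\HH^n$ as one sheet of the hyperboloid $Q=-1$. A subspace $W$ of signature $(3,1)$ cuts out a totally geodesic subspace $\HH_W$, and
\begin{equation}\label{Distance}
\sinh^2d(x,\HH_W)=Q(x^\perp),
\end{equation}
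where $x^\perp$ is the component of $x$ orthogonal to $W$ with respect to $Q$. If $W$ is rational and anisotropic, then its stabilizer in $O(L,Q)$ acts cocompactly on $\HH_W$, by Godement's criterion \cite{Morris}.

\begin{proof}[Proof of Theorem \ref{Chaos}]
Write $M=\Gamma\backslash\HH^n$. Rescaling $Q$ and changing $L$ does not affect the commensurability class of $O(L,Q)$. We may therefore assume that in the coordinates \eqref{Coordinates} we have $L=\ZZ\oplus\Lambda\oplus\ZZ$, where $Q$ is integral on $\Lambda$ and $Q(z_0)=1$ for some $z_0\in\Lambda$. Let $\Gamma_0$ be the subgroup of $O(L,Q)$ preserving $\HH^n$, and choose $j$ so that $\gamma^j\in\Gamma$ for all $\gamma\in\Gamma_0$. If $\Gamma=\Gamma_0$, we can take $j=1$.

Put $w=(1,0,-1)$, $\ell=B(\cdot,w)=m-m'$, and $r=1$. Since $Q(w)=1$, the space $\ker\ell$ is non-degenerate, and it contains the isotropic vector $(1,z_0,1)$. The vector $(t,z_0,0)$ shows that every integer $t$ is admissible.

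Let $v\in L$ satisfy $Q(v)=1$ and $B(v,w)=t\geq3$. The reflections $s_v(x)=x-B(x,v)v$ and $s_w$ belong to $\Gamma_0$, and their mirrors lie at distance $\cosh^{-1}(t/2)$ from each other. Hence $(s_vs_w)^j\in\Gamma$ translates by $2j\cosh^{-1}(t/2)$ along the geodesic $G_v$ cut out by the plane $\RR v+\RR w$. The form $Q$ restricts to $X^2+tXY+Y^2$ on this plane, so $G_v$ is defined over $\QQ(\sqrt{t^2-4})$. A fundamental domain for the action of $\langle s_v,s_w\rangle$ on $G_v$ is the segment between the two mirrors, whose endpoints are, up to sign,
\[
x_1=\frac{v-(t/2)w}{\sqrt{t^2/4-1}},\qquad x_2=\frac{w-(t/2)v}{\sqrt{t^2/4-1}}.
\]

For large $t$, take $v$ to be any of the $\gg_\epsilon t^{1-\epsilon}$ vectors supplied by Theorem \ref{Near}. Since $\|v\|\leq Rt$, the point $x_1$ lies in a fixed compact set $K\subset\HH^n$. Since $\dist(v,W_i)\leq R$ for some $i$, it follows from \eqref{Distance} that $x_1$ and $x_2$ are within a bounded distance of $\HH_{W_i}$. By convexity, so is the segment joining them. Thus $G_v\subset\Gamma_0K'$ for a compact set $K'$ that is independent of $t$ and $v$. As $\Gamma\cap\Gamma_0$ has finite index in $\Gamma_0$, the image $Y$ of $\Gamma_0K'$ in $M$ is compact.

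It remains to count the geodesics. The plane $\RR v+\RR w$ determines $v$ up to two choices. A closed geodesic of length $O(\log t)$ has only $O(\log t)$ lifts that meet $K$, because one period is covered by $O(\log t)$ segments of length one, and boundedly many $\Gamma$-translates of each segment meet $K$. So the $G_v$ project to $\gg_\epsilon t^{1-\epsilon}$ distinct closed geodesics. For each of the finitely many small values of $t$, we enlarge $Y$ to contain the geodesic coming from $v=(t,z_0,0)$.
\end{proof}

\section{Remaining Questions and a Counter-Example:}

We finish by marking the limits of these results.

\begin{problem}
Does Theorem \ref{Quadrics} hold for $n=3$ and $r=0$? In particular, does Corollary \ref{Spheres} hold for $S^2$?
\end{problem}

\begin{remark}
In this dimension, an isotropic space has no anisotropic subspace of dimension greater than $3$. Our construction then leads to binary forms, which miss almost all integers.
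\end{remark}

\begin{remark}
Some restriction on $n$ is necessary, since Corollary \ref{Spheres} is false for $S^1$. By Hecke's equidistribution theorem, there are primes $p=a^2+b^2$ with $b/a$ arbitrarily small. Up to signs and the order of the coordinates, the only rational point of $S^1$ with denominator $p$ is $(a^2-b^2,2ab)/p$, and it lies within $O(b/a)$ of a point with denominator $1$.
\end{remark}

\begin{problem}
Can similarity be replaced by equality in part (3) of Theorem \ref{Explicit}, possibly with a larger bound? Part (2) gives this for rational integers.
\end{problem}

\begin{problem}
When $\ker\ell$ is non-degenerate, can the number of vectors in Theorem \ref{Quadrics} be raised to $|m|^{n-2-\epsilon}$ if $c$ is allowed to depend on $\epsilon$?
\end{problem}

\end{document}
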